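# Equidistribution of preimages over non-archimedean fields: a resolution of Gignac's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gignac conjectured that, for a polarized endomorphism over a non-archimedean field, the iterated preimages of any Berkovich point equidistribute to the canonical measure of the smallest totally invariant subvariety containing that point. We prove this in every dimension, with exponential speed, whenever the characteristic of the field does not divide the degree. No assumption is made on the reduction or on the residue characteristic. We also show that the conjecture, as stated, is false over every field of positive characteristic. More generally, we construct the equilibrium measure and prove equidistribution of preimages for rational maps of large topological degree.

## 1. Introduction

Let $K$ be an algebraically closed field, complete for a possibly trivial non-archimedean absolute value. Varieties are integral, and $X^{an}$ is the Berkovich analytification of $X$. An endomorphism $f$ of a projective variety is *polarized of degree* $d\ge2$ if $f^*L\simeq L^d$ for some ample $L$. A set $Z$ is *totally invariant* if $f^{-1}(Z)=Z$.

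Over $\mathbb C$, the preimages of every point outside a proper totally invariant algebraic set equidistribute to the equilibrium measure. In higher dimension this is due to Briend–Duval [BD] and Dinh–Sibony [DS1]. Over $K$, Chambert-Loir [CL] constructed a canonical probability measure on $X^{an}$, and Gignac made the following conjecture in 2012.

**Conjecture** ([Gi, Introduction]). *Let $f:X\to X$ be a flat polarized endomorphism of degree $d\geq 2$ and let $x\in X^{an}$. Let $Y$ be the smallest totally invariant Zariski closed set with $x\in Y^{an}$. Let $Y_0$ be the component of $Y$ with $x\in Y_0^{an}$, and let $m\ge1$ satisfy $f^{-m}(Y_0)=Y_0$. Then the iterated $f^m$-preimages of $x$ equidistribute to the Chambert-Loir measure of $f^m|_{Y_0}$.*

### Previous results

* Favre and Rivera-Letelier [FRL] treated $X=\mathbb P^1$.
* Gignac [Gi] treated maps of good reduction, when the residue characteristic does not divide $d$ and the reduction of $x$ avoids the exceptional set of the reduced map. For trivially valued $K$ he also treated tame points $x$.
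* Equidistribution theorems for points of small height apply when $f$ and $x$ are defined over suitable global fields. Yuan [Y] treated number fields. Guo, Shang, Yang and Yuan [GSYY] recently treated the *fully transcendental* valuations of finitely generated fields, and showed that equidistribution of small points can fail at other valuations. Their hypothesis excludes, for example, an endomorphism of $\mathbb P^2$ over $\mathbb Q_p$ with a transcendental coefficient.

To my knowledge the conjecture was open for $\mathbb P^2$ over $\mathbb C_p$, even for maps of good reduction.

### New results

*Test functions* are the usual model functions with real constants allowed (§2.3). They are dense in $C^0(X^{an})$.

**Theorem A.** *The conjecture holds whenever the inseparable degree of $f^m|_{Y_0}$ is less than $d^m$. In particular, it holds for all $X,f,x$ if $\operatorname{char}K=0$ or $\operatorname{char}K\nmid d$. The convergence is exponentially fast on test functions.*

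**Theorem B.** *Let $\operatorname{char}K=p>0$ and let $d>1$ be a power of $p$. The conjecture fails for the endomorphism of $\mathbb P^2$ given by*
$$f(z_1,z_2)=(z_1+z_2^d,\ z_1^d).$$
*If $K$ is nontrivially valued, it fails at a point of $\mathbb P^2(K)$.*

Thus the conjecture holds over a given field $K$ if and only if $\operatorname{char}K=0$. We do not classify the inseparable maps for which it fails.

Theorem A comes from results that need neither a polarization nor flatness. Let $X\subset\mathbb P^N$ be a normal projective variety of dimension $k\ge1$, with hyperplane class $H$. Let $f:X\dashrightarrow X$ be dominant, of degree $D=[K(X):f^*K(X)]$ and inseparable degree $\iota$. If $p_1,p_2$ are the projections of the normalized graph of $f^n$, put
$$d_n=p_1^*H\cdot p_2^*H^{k-1},\qquad \lambda=\limsup d_n^{1/n}\geq 1 .$$
So $\lambda$ is the $(k-1)$-st dynamical degree. We assume
$$\iota\lambda<D. \tag{H}$$
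For separable maps this is the usual condition of large topological degree. For polarized maps $D=d^k$ and $\lambda=d^{k-1}$, so it reads $\iota<d$.

Choose dense open sets $U,V\subset X$ such that $f:V\to U$ is a finite morphism whose geometric fibres have exactly $D/\iota$ points. Call $x\in X^{an}$ *admissible* if $x$ and all its iterated preimages under this morphism lie in $U^{an}$. Every point outside a countable union of proper subvarieties is admissible.

**Theorem C.** *Assume (H). There is an $f$-invariant Radon probability measure $\mu_f$ on $X^{an}$, giving no mass to proper subvarieties, such that $D^{-n}f^{n*}\delta_x\to\mu_f$ for every admissible $x$. If $f$ is polarized, $\mu_f$ is the Chambert-Loir measure.*

This is the non-archimedean counterpart of a theorem of Guedj [Gu]. In the next statement, $\ell_Z(x)$ is one plus the logarithm of the inverse distance from $x$ to $Z$ (§2.1).

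**Theorem D.** *Assume (H), and that $f$ is a finite morphism.*

1. *There is a largest proper totally invariant Zariski closed set $\mathcal E$. We have $D^{-n}f^{n*}\delta_x\to\mu_f$ if and only if $x\notin\mathcal E^{an}$.*
2. *There is $\theta_0<1$ such that, for every test function $\varphi$, all $x\notin\mathcal E^{an}$ and all $n$,*
$$|\langle D^{-n}f^{n*}\delta_x-\mu_f,\varphi\rangle|\le C_\varphi\,\ell_{\mathcal E}(x)\,\theta_0^n .$$
3. *For every $\theta\in(\iota\lambda/D,1)$ there is a Zariski closed set $E\subsetneq X$ with $f(E)\subset E$ such that the same estimate holds with $(E,\theta)$ in place of $(\mathcal E,\theta_0)$.*
4. *$\mu_f$ is the only Radon probability measure $\mu$ with $f^*\mu=D\mu$ and $\mu(\mathcal E^{an})=0$.*

For separable polarized maps, (3) allows every $\theta>1/d$. No $\theta<1/d$ is possible in general (§7).

### Method

We use the strategy of Ahn's work on currents of higher bidegree on $\mathbb P^k(\mathbb C)$ [A], which builds on Dinh [Di] and Dinh–Sibony [DS2]. A multiplicity cocycle confines the large multiplicities of the iterates to an invariant set $E$. Outside $E$, a Łojasiewicz inequality holds with a good exponent, at the cost of a power of the distance to $E$. Backward orbits approach $E$ at most exponentially fast, so this cost is negligible if one regularizes at a doubly exponentially small scale.

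We replace the analytic parts of that strategy as follows. Regularization becomes the passage from $x$ to a generic point of a small ball around $x$, over a larger field. Potential theory is replaced by degree bounds for norms of rational functions.

## 2. Preliminaries

Throughout, $\Omega$ denotes an algebraically closed complete valued extension of $K$. **Constants never depend on $\Omega$.** Every point of $X^{an}$ is the image of a point of some $X(\Omega)$, and we evaluate functions on $X^{an}$ at such points. A point is *generic* if it lies over the generic point of the $K$-scheme $X$. The Gauss point of $\mathbb P^{k,an}$ is denoted by $\gamma$.

### 2.1. Distances

Represent points of $\mathbb P^N(\Omega)$ by vectors of sup norm one, and put
$$\operatorname{dist}(x,y)=\max_{i,j}|x_iy_j-x_jy_i|,\qquad v(x,y)=-\log\operatorname{dist}(x,y)\ge0 .$$
This distance is ultrametric and invariant under $\mathrm{GL}_{N+1}(\Omega^\circ)$. After multiplying the representative of $y$ by a unit, we have $\|x-y\|\le\operatorname{dist}(x,y)$.

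Let $Z$ be a closed subscheme of a projective $K$-scheme. Choose homogeneous equations $P_i$ for $Z$ with coefficients in $K^\circ$, and put
$$w_Z(x)=-\log\max_i|P_i(x)|,\qquad \ell_Z=1+w_Z,\qquad w_\emptyset=0 .$$
The ultrametric inequality gives
$$\ell_Z(y')\ge\min\{\ell_Z(y),v(y,y')\}. \tag{1}$$

Up to bounded functions, these local heights have the following standard properties [S]. They are independent of choices, commute with pullback, and increase with $Z$. They turn intersections into minima and products of ideals into sums. The local height of the diagonal is $v$. The bounds come from polynomial identities over $K$, so they are uniform in $\Omega$.

If $Z\subset Z'$ as schemes outside a closed set $Z''$, then $I_{Z''}^rI_{Z'}\subset I_Z$ for some $r$. Hence, for some $A$,
$$w_Z\le w_{Z'}+A\,\ell_{Z''}. \tag{2}$$
Taking $Z'=\emptyset$, we see that a set-theoretic inclusion $Z\subset Z''$ gives $w_Z\le A\ell_{Z''}$.

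### 2.2. Pulling back points

Let $g:V\to U$ be a finite surjective morphism of varieties of degree $e$, with $U$ normal. Let $q:W\to U$ be the normalization of $U$ in a normal closure of $K(V)/K(U)$. The $K(U)$-embeddings of $K(V)$ in $K(W)$ give morphisms $\sigma_1,\dots,\sigma_e:W\to V$, where each is repeated as often as the inseparable degree. For $x\in U(\Omega)$ put
$$g^*x=\sum_{i=1}^e[\sigma_i(\tilde x)],\qquad \tilde x\in q^{-1}(x).$$
The group $\operatorname{Aut}(W/U)$ is transitive on geometric fibres [Bo, V.2.3], so this cycle is well defined. Its support is $g^{-1}(x)$. Let $\kappa_g(y)$ be the coefficient of $y$ in $g^*(g(y))$. It is a multiple of the inseparable degree, with equality on a dense open set.

Let $U'\subset U$ be open, and let $h$ be a polynomial whose coefficients are regular functions on $g^{-1}(U')$. By normality, the field norm $N_g(h)$ has coefficients regular on $U'$, and
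$$N_g(h)(x)=\prod_{y\in g^*x}h(y). \tag{3}$$
Here and below, sums and products over cycles count multiplicity.

Formula (3) characterizes $g^*x$. By transitivity of norms, pullback is therefore compatible with composition, and $\kappa$ is multiplicative. Formula (3) also shows that, for any morphism $V\to\mathbb P^N$, the Chow form
$$x\longmapsto\prod_{y\in g^*x}(y_0T_0+\dots+y_NT_N)$$
defines a morphism from $U$ to a projective space. To see this, divide the coordinates by a linear form that does not vanish on a given fibre.

For finite flat $g$ over any variety, we let $g^*x$ be the cycle of the scheme-theoretic fibre. Then (3) holds with the determinant norm. So the Chow form is again a morphism, and the two definitions agree when both apply.

The measure $g^*\delta_x$ is the image of $g^*x$ in $V^{an}$. It depends only on the image of $x$ in $U^{an}$. For flat $g$ it is the usual pullback by local degrees.

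### 2.3. Test functions

An *elementary function* on $X\subset \mathbb P^N$ is a function
$$\psi=\log\max_i c_i|s_i/s|,$$
where $c_i>0$ are finitely many real numbers and $s,s_i$ are forms of the same degree, not identically zero on $X$. It is finite at generic points.

A *test function* is a real linear combination of functions
$$\log\frac{\max_i c_i|s_i|}{\max_j c'_j|s'_j|}, \tag{4}$$
where all the forms have the same degree and neither family has a common zero on $X$. On generic points, (4) is a difference of two elementary functions.

The rational multiples of the functions (4) form a $\mathbb Q$-vector space that is stable under $\max$, contains the constants and separates points. By the Stone–Weierstrass theorem, test functions are dense in $C^0(X^{an})$.

On representatives of norm one, the two maxima in (4) are bounded away from zero, by (2). Hence each test function $\varphi$ has a constant $R_\varphi$ such that
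$$v(y,y')\ge R_\varphi\ \Longrightarrow\ \varphi(y)=\varphi(y'). \tag{5}$$

## 3. A Łojasiewicz inequality for fibres

The following is an ultrametric form of the inequality used in [DS2, §4] and [A, §§3, 6].

**Lemma 1.** *Let $X$ be projective, let $E\subsetneq X$ be closed, and suppose that $U=X\setminus E$ is normal. Let $V\subset\mathbb P^N$ be a locally closed subvariety and $g:V\to U$ a finite surjective morphism of degree $e$. Suppose that $\kappa_g\le\delta$ on $V$. Then there is $A>0$ such that, for all $x,x'\in U(\Omega)$, we can write $g^*x=\sum[y_i]$ and $g^*x'=\sum[y_i']$ with*
$$v(y_i,y_i')\ge\frac{v(x,x')}{\delta}-A\,\ell_E(x)\qquad(1\le i\le e).$$

*Proof.* We may assume that $\delta$ is an integer and that $x\ne x'$.

*The Chow forms are close.* Let $c:U\to\mathbb P^M$ be the Chow form morphism, and let $\Gamma\subset X\times\mathbb P^M$ be the closure of its graph. Write points of $\Gamma\times\Gamma$ as $(x,c,x',c')$. Outside $\{x\in E\}$, the subscheme $\{x=x'\}$ is contained in $\{c=c'\}$. By (2),
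$$v(c(x),c(x'))\ge v(x,x')-A_1\ell_E(x).$$
So the Chow forms $F,F'$ of $g^*x,g^*x'$ can be chosen of Gauss norm one with
$$\|F-F'\|\le\eta:=\exp\big(-v(x,x')+A_1\ell_E(x)\big).$$

*Clusters have at most $\delta$ points.* Consider the closure of the image of
$$(q,\sigma_1,\dots,\sigma_e):W\to X\times(\mathbb P^N)^e.$$
Since $W$ is finite over $U$, taking the closure adds only points over $E$. If $I$ is a set of $\delta+1$ indices, the locus where all the $y_i$ with $i\in I$ coincide therefore lies over $E$. By (2),
$$\min_{i,j\in I}v(y_i,y_j)\le A_2\ell_E(x).$$
Thus every open ball of radius $s:=\exp(-A_2\ell_E(x))$ contains at most $\delta$ of the $y_i$. This is also true, trivially, when $\delta\ge e$.

*Matching.* Put $\rho=2(\eta s^{-e})^{1/\delta}$. It suffices to match the two cycles so that $\operatorname{dist}(y_i,y_i')\le\rho$. We may assume $\rho<1$.

Take any $z\in\mathbb P^N(\Omega)$, and move it to $[1:0:\dots:0]$ by $\mathrm{GL}_{N+1}(\Omega^\circ)$. For $0<t<1$, let $|\cdot|_t$ be the multiplicative Gauss norm with $|T_0|_t=t$ and $|T_j|_t=1$ for $j\ge1$. Then
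$$|y_0T_0+\dots+y_NT_N|_t=\max\{t,\operatorname{dist}(y,z)\}.$$
For $\rho\le t<1$ we get
$$|F|_t=\prod_i\max\{t,\operatorname{dist}(y_i,z)\}\ge t^\delta s^e>\eta\ge|F-F'|_t .$$
Hence $|F|_t=|F'|_t$ for these $t$.

The right derivative of $\log|F|_t$ with respect to $\log t$ at $t=\rho$ is the number of $y_i$ in the closed ball of centre $z$ and radius $\rho$. The same holds for $F'$. So each closed ball of radius $\rho$ contains equally many $y_i$ and $y_i'$. These balls partition $\mathbb P^N(\Omega)$, which gives the matching. ∎

## 4. Regularization of a point

Let $X\subset\mathbb P^N$ be normal and projective of dimension $k\geq1$. For $h\in K(X)^*$, let $\deg h$ be the degree of its polar divisor. Then $\deg h=\deg(1/h)$.

**Lemma 2.** *Let $g:X_1\to X_2$ be a generically finite surjective morphism of normal projective varieties. Let $\Delta$ be an effective Weil divisor on $X_1$, and suppose $\operatorname{div}h_i\ge-\Delta$ for $i=1,\dots,r$. Then every nonzero coefficient of $N_g(\sum t_ih_i)\in K(X_2)[t_1,\dots,t_r]$ has divisor $\ge-g_*\Delta$.*

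*Proof.* We have $\operatorname{div}N_g(h)=g_*\operatorname{div}h$ [Fu, Proposition 1.4]. So the value of the polynomial at any $t\in K^r$ lies in the vector space $H^0(X_2,\mathcal O(g_*\Delta))$. Since $K$ is infinite, the coefficients are $K$-linear combinations of these values. ∎

Let $\mathcal D\subset X^{an}$ be the set of generic points that induce the Gauss norm on $K[t_1,\dots,t_k]$ for some transcendence basis $t_1,\dots,t_k$ of $K(X)$. This set is nonempty. It is stable under taking preimages by dominant rational self-maps.

The next lemma is an inequality of Izumi type (compare [BFJ]).

**Lemma 3.** *For $\xi,\xi'\in\mathcal D$ there is $C$ such that*
$$\big|\log|h(\xi)|-\log|h(\xi')|\big|\le C\deg h\qquad\text{for all }h\in K(X)^*.$$

*Proof.* Let $m=\deg h$. Every prime divisor of $X$ lies in a hypersurface of at most the same degree that does not contain $X$: take the cone given by a general linear projection to $\mathbb P^k$. So there is a form $Q$ of degree $m$ whose divisor on $X$ dominates the polar divisor of $h$. By normality, $h=(hQ)/Q$ is a quotient of two sections of $\mathcal O_X(m)$.

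Choose a nontrivially valued $\Omega$ and points $x,x'\in X(\Omega)$ over $\xi,\xi'$. Choose a smooth connected projective curve $B$ over $\Omega$, a morphism $B\to X_\Omega$, and points $b,b'\in B(\Omega)$ mapping to $x,x'$. Since $x$ is generic, every $h\in K(X)^*$ pulls back to a nonzero rational function on $B$. Its degree is at most $C_1\deg h$, where $C_1$ is the degree of the pullback of $\mathcal O_X(1)$.

We claim that $B^{an}\to X^{an}$ is constant near $b$. Let $t_1,\dots,t_k$ be a transcendence basis on which $\xi$ induces the Gauss norm. Take a connected neighbourhood of $b$ that maps into the domain of the $t_i$, and on which $|t_i-t_i(b)|<1$ for all $i$. If $P\in K[t]$ has Gauss norm one, then on this neighbourhood
$$|P(t)-P(t(b))|<1=|P(t(b))|.$$
So the neighbourhood maps into the finite set of extensions of the Gauss norm to $K(X)$. The claim follows by connectedness, and it holds equally at $b'$.

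Hence there are points of type 2 in $B^{an}$ mapping to $\xi$ and $\xi'$. Fix a path joining them; it has finite length. By the slope formula [BPR, §5], $\log|h|$ is piecewise affine on this path, with slopes bounded in absolute value by the degree of $h$ on $B$. The lemma follows. ∎

Fix $\xi_0\in\mathcal D$.

**Lemma 4.** *There is $C$ with the following property. For every $x\in X(\Omega)$ and every $R\ge1$, there are an extension $\Omega'$ of $\Omega$ and a generic point $x'\in X(\Omega')$ such that $v(x,x')\ge R$ and*
$$\big|\log|h(x')|-\log|h(\xi_0)|\big|\le CR\deg h\qquad\text{for all }h\in K(X)^*.$$

We call such an $x'$ an *$R$-regularization* of $x$.

*Proof.* Fix a finite linear projection $\pi:X\to\mathbb P^k$, of degree $e$. Let $A$ be the constant of Lemma 1 for $\pi$, with $E=\emptyset$ and $\delta=e$. Put $R'=e(R+A)$.

Let $z$ be a representative of $\pi(x)$ of norm one. Give $\Omega(\tau_0,\dots,\tau_k)$ the Gauss norm with all radii equal to $\exp(-R')$. Let $\Omega'$ contain this field, and put $z'=z+\tau$. Translation by $z$ preserves the Gauss norm of radius one. So, for every form $P$ of degree $m$ over $K$,
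$$\exp(-mR')\,\|P\|\le|P(z')|\le\|P\|. \tag{6}$$
In particular $z'$ is generic. Since $v(z,z')\ge R'$, Lemma 1 gives a point $x'\in\pi^{-1}(z')$ with $v(x,x')\ge R$. This point is generic too.

Let $\deg h=m$. By Lemma 2, applied to the functions $1$ and $h$,
$$N_\pi(T-h)=T^e+\sum_{j=1}^e\frac{P_j}{P_0}T^{e-j},$$
with forms $P_j$ of degree $m$ and $P_0\ne0$. By (3) and the Newton polygon, every generic $u\in\mathbb P^{k,an}$ satisfies
$$\max_{\pi(y)=u}\log|h(y)|=\max_{1\le j\le e}\frac1j\log\Big|\frac{P_j}{P_0}(u)\Big| .$$
Compare $u=z'$ with $u=\gamma$ using (6). Then apply Lemma 3 to the finitely many points of $\pi^{-1}(\gamma)\subset\mathcal D$. This gives
$$\log|h(x')|\le\max_{\pi(\xi)=\gamma}\log|h(\xi)|+mR'\le\log|h(\xi_0)|+m(C+R').$$
The same bound for $1/h$ finishes the proof. ∎

## 5. The equilibrium measure

In §§5–7 we assume (H). Put
$$\Lambda\varphi(x)=D^{-1}\sum_{y\in f^*x}\varphi(y),\qquad\text{so that}\qquad \Lambda^n\varphi(x)=\langle D^{-n}f^{n*}\delta_x,\varphi\rangle .$$
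At generic points this is defined for all $n$.

**Proposition 5.** *Let $\lambda/D<a<1$, and let $\psi$ be a linear combination of elementary functions.*

1. *The limit $I(\psi)=\lim_n\Lambda^n\psi(\xi)$ exists in $\mathbb R$ and is the same for all $\xi\in\mathcal D$.*
2. *There is $C$ such that, for all $n$, all $R\geq 1$ and every $R$-regularization $x'$ of any point,*
$$|\Lambda^n\psi(x')-I(\psi)|\le CRa^n .$$

*Proof.* We may assume $\psi=\log\max c_i|s_i/s|$, with forms of degree $m$. Write
$$N_{f^n}\Big(\sum_i t_i\,s_i/s\Big)=\sum_\alpha h_\alpha t^\alpha .$$
The Gauss norm with $|t_i|=c_i$ is multiplicative. So (3) gives, at every generic point,
$$\Lambda^n\psi=D^{-n}\log\max_\alpha c^\alpha|h_\alpha| .$$
Apply Lemma 2 on the normalized graph of $f^n$, with $g=p_2$ and $\Delta=p_1^*\operatorname{div}s$. It gives $\deg h_\alpha\le md_n$ for each nonzero $h_\alpha$. Since $d_n/D^n=O(a^n)$, Lemmas 3 and 4 yield
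$$|\Lambda^n\psi(\xi)-\Lambda^n\psi(\xi_0)|\le C_\xi a^n\quad(\xi\in\mathcal D),\qquad|\Lambda^n\psi(x')-\Lambda^n\psi(\xi_0)|\le CRa^n .$$
Now $\Lambda^{n+1}\psi(\xi_0)$ is an average of $\Lambda^n\psi$ over the finite set $f^{-1}(\xi_0)\subset\mathcal D$. Hence $\Lambda^{n+1}\psi(\xi_0)-\Lambda^n\psi(\xi_0)=O(a^n)$. Both assertions follow. ∎

By density of test functions, the probability measures $\mu_n=D^{-n}f^{n*}\delta_{\xi_0}$ converge weakly. Let $\mu_f$ be their limit. Then $\int\varphi\,d\mu_f=I(\varphi)$ for every test function $\varphi$.

*No mass on subvarieties.* Let $s$ be a form of degree $m$, nonzero on $X$. The elementary function
$$\psi_s=\log\max_i|z_i^m/s|$$
is continuous from $X^{an}$ to $(-\infty,+\infty]$. Therefore $\int\psi_s\,d\mu_f\le\lim\int\psi_s\,d\mu_n=I(\psi_s)<\infty$, and $\mu_f(\{s=0\})=0$.

*Invariance.* We have $f_*\mu_{n+1}=\mu_n$, and $f$ is continuous outside a closed set of $\mu_f$-measure zero. Hence $f_*\mu_f=\mu_f$.

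*The polarized case.* If $K$ is trivially valued, $\mathcal D$ consists of the trivial norm on $K(X)$. Both $\mu_f$ and the canonical measure are then the Dirac mass at this point.

Otherwise, embed $X$ by a power of the polarization and let $\pi:X\to\mathbb P^k$ be a finite linear projection. Give $\mathcal O(1)$ its standard metric. By construction, the Chambert-Loir measure of $f$ is the limit of the normalized measures $c_1((\pi f^n)^*\overline{\mathcal O(1)})^k$. For a finite surjective $g:X\to\mathbb P^k$ we have the standard formula
$$c_1(g^*\overline{\mathcal O(1)})^k=g^*\delta_\gamma .$$
Indeed, the left side gives each point over $\gamma$ its residue degree, which equals its local degree by the stability theorem [BGR, 5.3.2]. So the Chambert-Loir measure is the limit of $(\deg\pi)^{-1}D^{-n}f^{n*}\pi^*\delta_\gamma$. By Proposition 5(1), this limit is $\mu_f$.

## 6. Proof of Theorem C

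It remains to prove convergence at admissible points. As in [BD] and [Gu], we discard a summable proportion of backward orbits at each step.

Put $E=X\setminus U$ and $\ell=\ell_E$. Fix $a$ with $\lambda/D<a<1/\iota$. We have $\ell\le C+\psi_s$ for some form $s$. By Proposition 5, every $R$-regularization $x'$ therefore satisfies
$$\Lambda^n\ell(x')\le C+CRa^n. \tag{7}$$

Let $x\in X(\Omega)$ be admissible. Counted with multiplicity, it has $D^n$ backward orbits $(x_0=x,x_1,\dots,x_n)$. We give them equal probability. Generic points are admissible, and $\kappa_f=\iota$ on $V$. So, for generic $x'$, repeated use of Lemma 1 matches the backward orbits of $x$ and $x'$ in such a way that
$$v(x_n,x'_n)\ge\iota^{-n}v(x,x')-A\sum_{j<n}\ell(x_j). \tag{8}$$

Let $T\ge1$ and $M_j=T(j+1)^2$. Call a backward orbit *$n$-good* if $\ell(x_j)\le M_j$ for all $j<n$. Let $\epsilon_n$ be the probability that an orbit is $n$-good and $\ell(x_n)>M_n$.

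For a given $n$, let $x'$ be an $R_n$-regularization of $x$, where
$$R_n=(A+1)\,T\,(n+1)^3\,\iota^n .$$
By (8), every $n$-good orbit satisfies $v(x_n,x_n')\ge M_n$. If also $\ell(x_n)>M_n$, then $\ell(x_n')\ge M_n$ by (1). Markov's inequality and (7) give
$$\epsilon_n\le\frac{C+CR_na^n}{M_n}\le\frac{C'}{T(n+1)^2}+C'(n+1)(\iota a)^n,$$
with $C'$ independent of $T$ and $n$.

Let $\varepsilon>0$. Choose $n_0$ so that the second terms, summed over $n\ge n_0$, total less than $\varepsilon$. Then choose $T$ so large that the first terms total less than $\varepsilon$ and $\epsilon_n=0$ for $n<n_0$. The last condition can be met because only finitely many points $x_n$ occur for $n<n_0$, and they all lie in $U$. With these choices, for every $n$, an orbit is $n$-good with probability at least $1-2\varepsilon$.

Let $\varphi$ be a test function. For large $n$ we have $M_n\ge R_\varphi$, so $\varphi(x_n)=\varphi(x_n')$ on $n$-good orbits by (5). Proposition 5 now gives
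$$|\Lambda^n\varphi(x)-I(\varphi)|\le4\varepsilon\|\varphi\|_\infty+C_\varphi R_na^n .$$
The last term tends to zero, and $\varepsilon$ is arbitrary. ∎

## 7. Proof of Theorem D

Now $f$ is a finite morphism. The next lemma is the part of the theory of multiplicity cocycles [Di] that we need. We give a proof valid in any characteristic.

**Lemma 6.** *For every closed $Z\subsetneq X$ and every $\varepsilon>0$, there are a closed set $E\subsetneq X$ with $f(E)\subset E$ and a constant $C$ such that*
$$f^n(y)\notin E\ \Longrightarrow\ \#\{0\le j<n: f^j(y)\in Z\}\le\varepsilon n+C .$$

*Proof.* We use induction on $\dim Z$, the empty case being trivial. Dividing $\varepsilon$ among the components, we may assume that $Z$ is irreducible.

If $f^j(Z)\subset Z$ for some $j\ge1$, take $E=\bigcup_{i<j}f^i(Z)$. There are then no visits to $Z$ to count.

Otherwise choose an integer $J\ge2/\varepsilon$. The set $Z'=\bigcup_{j=1}^J(Z\cap f^{-j}Z)$ has smaller dimension than $Z$. Two visits to $Z\setminus Z'$ are more than $J$ steps apart, so there are at most $\varepsilon n/2+1$ of them. Apply the induction hypothesis to $Z'$ and $\varepsilon/2$. ∎

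**Proof of (3).** Choose $a>\lambda/D$ and $b>\iota$ with $ab<\theta$. Let $Z\subsetneq X$ be a closed set outside which $\kappa_f=\iota$. Apply Lemma 6 with $\varepsilon$ so small that $\iota D^\varepsilon<b$. Whenever $f^n(y)\notin E$, multiplicativity gives
$$\kappa_{f^n}(y)\le\iota^nD^{\varepsilon n+C}.$$
So we can fix $n_1\ge1$ with $\kappa_{f^{n_1}}\le b^{n_1}$ over $X\setminus E$.

Give $E$ its reduced structure. Then $E\subset f^{-1}(E)$ as schemes, so
$$\ell_E(y)\le\ell_E(f(y))+C. \tag{9}$$

Let $x\notin E$, let $x'$ be generic, and write $n=jn_1+r$ with $0\le r<n_1$. Apply Lemma 1 $j$ times to $f^{n_1}$ over $X\setminus E$, with $\delta=b^{n_1}$. Then apply it once to $f^r$ over all of $X$, with $\delta=D^{n_1}$. By (9), each step loses at most $C(n+1)\ell_E(x)$. We obtain a matching of $f^{n*}x$ with $f^{n*}x'$ in which matched points satisfy
$$v(y,y')\ge D^{-n_1}b^{-n}v(x,x')-C(n+1)^2\ell_E(x).$$

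Let $\varphi$ be a test function. Take for $x'$ an $R$-regularization of $x$, with
$$R=C'_\varphi\,b^n(n+1)^2\ell_E(x).$$
If $C'_\varphi$ is large enough, matched points satisfy $v(y,y')\ge R_\varphi$. Then $\Lambda^n\varphi(x)=\Lambda^n\varphi(x')$ by (5). Proposition 5 gives
$$|\Lambda^n\varphi(x)-I(\varphi)|\le C(ab)^n(n+1)^2\ell_E(x)\le C_\varphi\theta^n\ell_E(x).$$

**Proof of (2).** Fix one pair $(E,\theta)$ as in (3), and put
$$E_n=\{x: f^{-n}(x)\subset E\}.$$
With the notation of §2.2 for $g=f^n$, we have $q^{-1}(E_n)=\bigcap_i\sigma_i^{-1}(E)$. Since $q$ is finite and surjective, $E_n$ is closed. Since $f(E)\subset E$, the sets $E_n$ decrease. They are therefore equal to a fixed closed set $\mathcal E\subset E$ for all $n\ge n_2$, for some $n_2\ge1$.

The equality $E_{n_2+1}=E_{n_2}$ gives $f^{-1}(\mathcal E)\subset\mathcal E$. The decreasing sequence $f^{-j}(\mathcal E)$ stabilizes and $f$ is surjective, so $f^{-1}(\mathcal E)=\mathcal E$. We prove the estimate for this set; its maximality is shown below.

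Apply inequality (2) on the cover $W$ attached to $f^{n_2}$, where $\bigcap_i\sigma_i^{-1}(E)=q^{-1}(\mathcal E)$ as sets. It shows that every $x\notin\mathcal E$ has a preimage $y_*\in f^{-n_2}(x)$ with
$$\ell_E(y_*)\le A\,\ell_{\mathcal E}(x).$$
As in (9), every $y\in f^{-n_2}(x)$ satisfies $\ell_{\mathcal E}(y)\le\ell_{\mathcal E}(x)+C_0$. Choose $T$ so large that
$$\theta_1:=(1-D^{-n_2})(1+C_0/T)<1.$$

Let $\varphi$ be a test function with $I(\varphi)=0$, and put
$$u_n=\sup_{x\notin\mathcal E^{an}}\frac{|\Lambda^n\varphi(x)|}{T+\ell_{\mathcal E}(x)}<\infty .$$
The number $\Lambda^{n+n_2}\varphi(x)$ is the average of $D^{n_2}$ values $\Lambda^n\varphi(y)$. Bound one of them, at $y_*$, by part (3). Bound the others using $u_n$. This gives
$$u_{n+n_2}\le\theta_1u_n+C_\varphi\theta^n .$$
Hence $u_n=O(\theta_0^n)$ for any $\theta_0$ with $\max\{\theta,\theta_1^{1/n_2}\}<\theta_0<1$.

**Proof of (1).** Part (2) gives convergence outside $\mathcal E^{an}$. Let $Z\subsetneq X$ be closed and totally invariant, and let $x\in Z^{an}$. The measures $D^{-n}f^{n*}\delta_x$ are carried by the compact set $Z^{an}$, which is $\mu_f$-null. So they do not converge to $\mu_f$. This shows that $Z\subset\mathcal E$, and also that convergence fails on $\mathcal E^{an}$.

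**Proof of (4).** Let $\varphi$ be a function of the form (4). By formula (3) and multiplicativity of Gauss norms, $D\Lambda\varphi$ is Zariski locally a difference of two functions $\log\max c^\alpha|h_\alpha|$, where the $h_\alpha$ are regular and have no common zero. So $\Lambda$ preserves $C^0(X^{an})$, and $D^{-1}f^*$ is its adjoint on measures.

From $\mu_{n+1}=D^{-1}f^*\mu_n$ we get $f^*\mu_f=D\mu_f$. Conversely, suppose that $f^*\mu=D\mu$ and $\mu(\mathcal E^{an})=0$. By part (1) and dominated convergence,
$$\int\varphi\,d\mu=\int\Lambda^n\varphi\,d\mu\longrightarrow\int\varphi\,d\mu_f .$$
This completes the proof of Theorem D. ∎

**Sharpness of the rate.** Take $f=[z_0^d:\dots:z_k^d]$ and $\varphi=\max\{\log(|z_1|/\|z\|),-1\}$. Then $I(\varphi)=0$ and
$$\Lambda^n\varphi=\max\{d^{-n}\log(|z_1|/\|z\|),-1\}.$$
So part (3) fails for this map if $\theta<1/d$.

## 8. Proof of Theorem A

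Use the notation of the conjecture and put $g=f^m$. The case $\dim Y_0=0$ is trivial. Otherwise let $\nu:\widetilde Y\to Y_0$ be the normalization, and let $\tilde g$ be the lift of $g|_{Y_0}$. This lift is polarized of degree $d^m$ and has inseparable degree less than $d^m$. So Theorems C and D apply to it.

The preimages in the conjecture are counted with their multiplicities in $X$. We compare these with the multiplicities in $\widetilde Y$. Let $e$ and $\tilde e$ be the degrees of the finite maps $g:X\to X$ and $\tilde g:\widetilde Y\to\widetilde Y$. We claim that
$$\tilde e\cdot g^*(\nu(y))=e\cdot\nu_*(\tilde g^*y)\qquad\text{for all }y\in\widetilde Y(\Omega). \tag{10}$$

By §2.2, the Chow forms of the two sides define morphisms from $\widetilde Y$ to the same projective space. It therefore suffices to check (10) at general closed points. The multiplicity of the flat map $g$ is upper semicontinuous on closed points [Gi, §2], so it is constant on a dense open subset of $Y_0$. On dense open sets, $\kappa_{\tilde g}$ is constant and $\nu$ is an isomorphism. Thus, for general $y$, both sides of (10) are cycles of degree $e\tilde e$ distributed uniformly on the set $g^{-1}(\nu(y))\subset Y_0$. This proves (10).

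Let $\mathcal E\subsetneq\widetilde Y$ be the exceptional set of $\tilde g$ and put $Z=\nu(\mathcal E)$. By (10), $g^{-1}(Z)=Z$. So $\bigcup_{j<m}f^{-j}(Z)$ is closed and totally invariant under $f$, and its dimension is less than $\dim Y_0$. By minimality of $Y$, we have $x\notin Z^{an}$.

Choose $y\in\widetilde Y^{an}$ over $x$. Then $y\notin\mathcal E^{an}$. Iterating (10) and applying Theorem D, we obtain
$$e^{-n}g^{n*}\delta_x=\nu_*\big(\tilde e^{-n}\tilde g^{n*}\delta_y\big)\longrightarrow\nu_*\mu_{\tilde g}.$$
By Theorem C and the projection formula, the limit is the Chambert-Loir measure of $g|_{Y_0}$.

Finally, embed $\widetilde Y$ by a high power of $\nu^*\mathcal O_X(1)$. Test functions on $X$ then pull back to test functions on $\widetilde Y$, so the convergence is exponential by Theorem D(2). If $\operatorname{char}K$ is zero or does not divide $d$, then $g|_{Y_0}$ is separable, because its degree is $d^{m\dim Y_0}$. ∎

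## 9. Proof of Theorem B

In homogeneous coordinates,
$$f=[z_0^d:\ z_0^{d-1}z_1+z_2^d:\ z_1^d].$$
These forms are defined over $\mathbb F_p$ and have no common zero. So $f$ is a flat polarized endomorphism with good reduction, and its Chambert-Loir measure is $\delta_\gamma$. Since $d$ is a power of $p$, the map $f$ is bijective on $\mathbb P^2(\Omega)$ for every $\Omega$.

**An invariant formal curve.** By Hensel's lemma there is $c\in T\,\mathbb F_p[[T]]$ with
$$c\,(1+Tc)=T.$$
To a series $\sum a_jT^j\in\mathbb F_p[[T]]$ associate the additive series $\sum a_jt^{d^j}$. This turns products into compositions. Let $\beta(t)$ correspond to $c$. Then $\alpha(t)=t+\beta(t)^d$ corresponds to $1+Tc$, so $\beta(\alpha(t))=t^d$. Therefore
$$f\big(t,\beta(t)\big)=\big(\alpha(t),\beta(\alpha(t))\big). \tag{11}$$
We have $\alpha'(t)=1$, and $\alpha$ has a compositional inverse in $\mathbb F_p[[t]]$.

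**The curve is transcendental.** Suppose that the homomorphism
$$K[z_1,z_2]\to K[[t]],\qquad P\mapsto P(t,\beta(t)),$$
has a nonzero kernel. The kernel then defines an irreducible projective curve $C$ with $K(C)\subset K((t))$. By (11), $f(C)=C$. The map $f|_C$ is injective, and it has degree $d$ by the projection formula. So it is purely inseparable, and $f^*K(C)=K(C)^d$. But $f^*z_1=\alpha(t)$ has derivative $1$, so it is not a $p$-th power. This is a contradiction.

**A totally invariant generic point.** Fix $0<r<1$. For series with bounded coefficients put $|\sum a_jt^j|_r=\max_j|a_j|r^j$. Define $\zeta\in\mathbb P^{2,an}$ by
$$|P(\zeta)|=|P(t,\beta(t))|_r .$$
By transcendence, $\zeta$ lies on no proper subvariety. So the conjecture predicts that its preimages equidistribute to $\delta_\gamma$.

Substitution of $\alpha$ or of its inverse does not increase $|\cdot|_r$, so both substitutions are isometries. By (11), $f(\zeta)=\zeta$. Since $f$ is bijective,
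$$d^{-2n}f^{n*}\delta_\zeta=\delta_\zeta\qquad\text{for all }n.$$
But $\zeta\ne\gamma$, because $|z_1(\zeta)|=r<1$. The conjecture therefore fails at $\zeta$.

**A classical point.** Suppose that $K$ is nontrivially valued. Take $t_0\in K$ with $0<|t_0|<1$, and put $x=(t_0,\beta(t_0))$. By (11), the unique $n$-th preimage of $x$ is $(t_n,\beta(t_n))$, where $t_n=\alpha^{\circ(-n)}(t_0)$. Since $|t_n|=|t_0|$, these points do not converge to $\gamma$.

For $n\ge1$ we have $(1+Tc)^n\ne1$. So $\alpha^{\circ n}(t)-t$ is a nonzero series with coefficients in $\mathbb F_p$, and it has no zero with $0<|t|<1$. Hence the $t_n$ are distinct. For $P\ne0$, the nonzero series $P(t,\beta(t))$ has only finitely many zeros in the disc $|t|\le|t_0|$. The backward orbit of $x$ is therefore Zariski dense, so $x$ lies in no proper totally invariant closed set. The conjecture fails at $x$. ∎

## References

[A] T. Ahn, *Equidistribution in higher codimension for holomorphic endomorphisms of $\mathbb P^k$*, Trans. Amer. Math. Soc. 368 (2016).

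[BPR] M. Baker, S. Payne, J. Rabinoff, *On the structure of non-Archimedean analytic curves*, Contemp. Math. 605 (2013).

[BGR] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean Analysis*, Springer, 1984.

[BFJ] S. Boucksom, C. Favre, M. Jonsson, *A refinement of Izumi's theorem*, in Valuation Theory in Interaction, EMS, 2014.

[Bo] N. Bourbaki, *Algèbre commutative*, Chapter V.

[BD] J.-Y. Briend, J. Duval, *Deux caractérisations de la mesure d'équilibre d'un endomorphisme de $\mathbb P^k(\mathbb C)$*, Publ. Math. IHÉS 93 (2001), 145–159.

[CL] A. Chambert-Loir, *Mesures et équidistribution sur les espaces de Berkovich*, J. Reine Angew. Math. 595 (2006), 215–235.

[Di] T.-C. Dinh, *Analytic multiplicative cocycles over holomorphic dynamical systems*, Complex Var. Elliptic Equ. 54 (2009), 243–251.

[DS1] T.-C. Dinh, N. Sibony, *Equidistribution towards the Green current for holomorphic maps*, Ann. Sci. École Norm. Sup. 41 (2008), 307–336.

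[DS2] T.-C. Dinh, N. Sibony, *Equidistribution speed for endomorphisms of projective spaces*, Math. Ann. 347 (2010), 613–626.

[FRL] C. Favre, J. Rivera-Letelier, *Théorie ergodique des fractions rationnelles sur un corps ultramétrique*, Proc. London Math. Soc. 100 (2010), 116–154.

[Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[Gi] W. Gignac, *Equidistribution of preimages over nonarchimedean fields for maps of good reduction*, Ann. Inst. Fourier 64 (2014), 1737–1779; arXiv:1208.5716.

[Gu] V. Guedj, *Ergodic properties of rational mappings with large topological degree*, Ann. of Math. 161 (2005), 1589–1607.

[GSYY] R. Guo, L. Shang, C. Yang, X. Yuan, *Equidistribution of small points over finitely generated fields*, arXiv:2609.07716 (2026).

[S] J. H. Silverman, *Arithmetic distance functions and height functions in Diophantine geometry*, Math. Ann. 279 (1987), 193–216.

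[Y] X. Yuan, *Big line bundles over arithmetic varieties*, Invent. Math. 173 (2008), 603–649.
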